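# Viscosity solutions for controlled stochastic Volterra equations with singular kernels

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a comparison principle for the fully nonlinear, possibly degenerate, second-order path-dependent equations associated with stochastic Volterra equations. The kernels may be singular; fractional kernels of every Hurst index are allowed. We deduce that the value of a Volterra control problem with controlled diffusion is the unique viscosity solution of its Bellman equation, and that zero-sum games have a value under the Isaacs condition. The main tool is a multiscale Lyapunov–Krasovskii functional, which plays the role of the one that Gomoyunov introduced for deterministic fractional systems.

## 1. Introduction

Consider the controlled stochastic Volterra equation

$$X_s=\omega(s)+\int_0^sK_1(s,r)\,b(r,X,a_r)\,dr+\int_0^sK_2(s,r)\,\sigma(r,X,a_r)\,dW_r. \tag{1}$$

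The basic example, from rough volatility, is $K_2(s,r)=(s-r)^{h-1/2}$ with $h<1/2$. Viens and Zhang [17] showed that the right state variable is the past of $X$ concatenated with its forward curve. Dynamic programming then leads formally to

$$\partial_tu+F(t,\omega,u,\nabla u,\nabla^2u)=0,\qquad u(1,\cdot)=g. \tag{2}$$

Here $\nabla u$ is the first derivative in the direction $K_1(\cdot,t)$, and $\nabla^2u$ is the second derivative in the direction $K_2(\cdot,t)$. For singular kernels these directions are unbounded, so they lie outside the state space. The problem is to find a viscosity theory with uniqueness for (2).

### Best previous results

* **No kernel.** For ordinary path-dependent SDEs, comparison principles were proved by Ekren–Touzi–Zhang [6], Ren–Touzi–Zhang [15], Zhou [18] and Tang–Zhou [16].
* **Singular kernels, no noise.** Gomoyunov proved uniqueness of minimax solutions for Caputo systems [9]. He later treated viscosity solutions and deterministic Volterra games [10, 11].
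* **Noise, regular kernels.** Possamaï and Talbi [14] obtain a viscosity characterization by lifting (1) to a Sobolev space. Their Section 7 leaves the singular case open, noting that it requires "a different lift and a matching viscosity/comparison theory".
* **Noise, singular kernels.** Uncontrolled Kolmogorov equations are treated in [3, 8], and linear–quadratic problems in [1]. Bolli and de Feo [2] construct mild solutions of the Bellman equation, and optimal feedbacks, for linear dynamics with a completely monotone kernel and additive uncontrolled noise.

### What is new

Theorem A is, to my knowledge, the first comparison principle for second-order equations (2) with singular kernels. Theorem B characterizes the value for nonlinear path-dependent dynamics with controlled, possibly degenerate diffusion, and for games. The kernels need not be of convolution type or completely monotone, and $F$ need not be convex. Proposition C shows that the verbatim Crandall–Lions definition cannot give uniqueness.

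### The idea

Gomoyunov's penalization [9, Section 5] is a sum of exponentially tempered fractional integrals. The tempering produces negative terms in the time derivative, which absorb the errors that the functional does not control. An exponential factor in time absorbs the remainder.

His functional needs paths with a bounded Caputo derivative, so it does not survive the addition of noise. We follow him in seeking a functional whose time derivative absorbs the errors, but use one tempered term for each dyadic scale and location. Each term is tempered at the rate at which the kernel acts on it. The resulting functional absorbs the Itô term and controls a Hölder norm. Its high-frequency tail also costs almost nothing, which reduces comparison to finite dimensions.

Three other ingredients are borrowed. Testing along maximizing sequences is due to Feng and Kurtz [7]. Maximizing out a penalized tail goes back to Lions [13]; see also [15]. Lemma 1 is a variant of Ciesielski's description of Hölder spaces [12].

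## 2. Setting and results

The time horizon is $1$. Let $\Omega=C([0,1];\mathbb R^n)$ with the supremum norm $\|\cdot\|$. All topological notions on paths refer to this norm. Let $\Omega^\gamma$ be the space of $\gamma$-Hölder paths, with norm $\|\omega\|_\gamma=\|\omega\|+[\omega]_\gamma$. Its closed ball $\Omega^\gamma_R$ of radius $R$ is compact in $\Omega$.

Let $\mathcal E$ be a separable Hilbert space, for instance a Euclidean space. Let $\mathbb S$ be the space of bounded self-adjoint operators on $\mathcal E$, with the operator norm.

### Kernels

For $m=1,2$, let $K_m:[0,1]^2\to L(\mathcal E,\mathbb R^n)$ be Borel, with $K_m(s,t)=0$ for $s\le t$. We assume throughout:

**(K1)** The map $t\mapsto K_m(\cdot,t)$ is continuous from $[0,1]$ to $L^1(0,1)$.

**(K2)** For some $H\in(0,1]$, we have $\|K_m(s,\cdot)-K_m(s',\cdot)\|_{L^m(0,1)}\le C|s-s'|^H$.

These hold with $H=\min(\alpha,h)$ for $K_1=(s-t)^{\alpha-1}$ and $K_2=(s-t)^{h-1/2}$, where $\alpha\in(0,1]$ and $h\in(0,1)$. They also hold for matrices whose entries have different orders.

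Non-separable coefficients $(s-t)^{h-1/2}\tilde\sigma(s,t,\omega,a)$ are included by taking $\mathcal E=W^{1,2}(0,1;\mathbb R^n)$ and $K_2(s,t)e=(s-t)^{h-1/2}e(s)$.

Fix any $\beta\in(0,H)$.

### Test functionals

Let $P_N\omega\in Z_N:=(\mathbb R^n)^{2^N}$ be the vector of averages of $\omega$ over the dyadic cells of length $2^{-N}$. Put $K_m^N(t)=P_NK_m(\cdot,t)\in L(\mathcal E,Z_N)$. This is continuous in $t$ by (K1).

A *cylindrical* functional has the form $\varphi(t,\omega)=\phi(t,P_N\omega)$ with $\phi\in C^{1,2}([0,1]\times Z_N)$. Its derivatives along the kernels are

$$\partial_t\varphi=\partial_t\phi,\qquad \nabla\varphi=(K_1^N)^*D\phi\in\mathcal E,\qquad \nabla^2\varphi=(K_2^N)^*D^2\phi\,K_2^N\in\mathbb S.$$

They do not depend on the choice of $N$. We identify $\varphi$ with $\phi$.

The class $\mathcal C$ of *test functionals* consists of those $\varphi:[0,1]\times\Omega^\beta\to\mathbb R$ for which there are cylindrical $\varphi_k$ such that, for all $R$ and all $T'<1$:

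* $\varphi_k\to\varphi$ uniformly on $[0,1]\times\Omega^\beta_R$;
* the three derivatives of $\varphi_k$ converge uniformly on $[0,T']\times\Omega^\beta_R$.

The limits are denoted $\partial_t\varphi,\nabla\varphi,\nabla^2\varphi$ and are regarded as part of the datum $\varphi$. The functional and its derivatives are continuous on the respective compact sets above.

**Definition.** An upper semicontinuous $u:[0,1]\times\Omega\to\mathbb R$ is a *viscosity subsolution* if the following holds. Whenever $\varphi\in\mathcal C$ and $M=\sup_{[0,1]\times\Omega^\beta}(u-\varphi)$ is finite, there are $(t_k,\omega_k)\in[0,1]\times\Omega^\beta$ with $(u-\varphi)(t_k,\omega_k)\to M$ and $t_k\to t_*$, such that either $t_*\in\{0,1\}$ or

$$\liminf_{k\to\infty}\ \big[\partial_t\varphi+F(\cdot,u,\nabla\varphi,\nabla^2\varphi)\big](t_k,\omega_k)\ge0. \tag{3}$$

A function $v$ is a *supersolution* if $-v$ is a subsolution for $\tilde F(t,\omega,r,q,\Gamma)=-F(t,\omega,-r,-q,-\Gamma)$. A *solution* is both.

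Section 5 shows that classical solutions are viscosity solutions.

### Comparison

Let $F:[0,1]\times\Omega\times\mathbb R\times\mathcal E\times\mathbb S\to\mathbb R$ be continuous and satisfy the following conditions.

**(F1)** $F(t,\omega,r,q,\Gamma)$ is nonincreasing in $r$ and nondecreasing in $\Gamma$.

**(F2)** For some $L$, with $L_\omega=L(1+\|\omega\|)$,
$$|F(t,\omega,r,q,\Gamma)-F(t,\omega,r,q',\Gamma')|\le L_\omega|q-q'|+L_\omega^2|\Gamma-\Gamma'|.$$

**(F3)** For all $R,\eta>0$ there is $\Lambda\ge1$ such that, with $d=\|\omega-\omega'\|$,
$$F(t,\omega,r,q,\Gamma)-F(t,\omega',r,q,\Gamma')\le\eta+\Lambda\big(\zeta d^2+(1+|q|)d\big)$$
whenever $\|\omega\|,\|\omega'\|,|r|\le R$, $\zeta\ge0$, and $\langle\Gamma e,e\rangle-\langle\Gamma'e',e'\rangle\le\zeta|e-e'|^2$ for all $e,e'\in\mathcal E$.

Condition (F3) is the path-space form of the usual structure condition of [5].

**Theorem A.** *Assume (F1)–(F3). Let $u$ be a subsolution and $v$ a supersolution, with $u,-v\le C(1+\|\omega\|^{n_0})$ for some $C,n_0$. If $u(1,\cdot)\le v(1,\cdot)$ on $\Omega$, then $u\le v$ on $(0,1]\times\Omega^\beta$. If $u$ and $v$ are continuous, then $u\le v$ on $[0,1]\times\Omega$.*

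### Control problems and games

Let $W$ be the canonical $n'$-dimensional Brownian motion with its augmented filtration. Write $\mathbb E_t$ for conditional expectation at time $t$. Let $\mathsf A,\mathsf C$ be compact metric spaces.

Let $b,\sigma,f$ be continuous maps from $[0,1]\times\Omega\times\mathsf A\times\mathsf C$ to $\mathcal E$, $\mathcal E^{n'}$ and $\mathbb R$ respectively. Assume that they are Lipschitz in $\omega$, uniformly in the other variables. Let $g:\Omega\to\mathbb R$ be Lipschitz.

Controls $a,c$ are progressively measurable processes with values in $\mathsf A,\mathsf C$. The state started from $(t,\omega)$ is the $\Omega$-valued process $(\mathbf X_r)_{r\in[t,1]}$ solving

$$\mathbf X_r(s)=\omega(s)+\int_t^rK_1(s,l)\,b(l,\mathbf X_l,a_l,c_l)\,dl+\int_t^rK_2(s,l)\,\sigma(l,\mathbf X_l,a_l,c_l)\,dW_l. \tag{4}$$

Note that $\mathbf X_r(s)=\mathbf X_1(s)$ for $s\le r$. So if $t=0$ and the coefficients at time $l$ depend only on the path up to $l$, then $X=\mathbf X_1$ solves (1), and $\mathbf X_r$ is the Viens–Zhang state.

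The payoff is

$$\mathcal J(t,\omega;a,c)=\mathbb E_t\Big[\int_t^1f(r,\mathbf X_r,a_r,c_r)\,dr+g(\mathbf X_1)\Big].$$

As in [4], a *strategy* maps the opponent's controls to one's own, in such a way that controls agreeing up to a stopping time have images agreeing up to that time. With $\mathfrak a,\mathfrak c$ ranging over strategies, set

$$V^-=\operatorname*{ess\,inf}_{\mathfrak c}\operatorname*{ess\,sup}_a\mathcal J(\cdot\,;a,\mathfrak c(a)),\qquad V^+=\operatorname*{ess\,sup}_{\mathfrak a}\operatorname*{ess\,inf}_c\mathcal J(\cdot\,;\mathfrak a(c),c).$$

Put $F^-=\sup_a\inf_c\mathcal H$ and $F^+=\inf_c\sup_a\mathcal H$, where

$$\mathcal H=\langle q,b\rangle+\tfrac12\sum_{k=1}^{n'}\langle\Gamma\sigma_k,\sigma_k\rangle+f.$$

**Theorem B.** *The values $V^\pm$ are deterministic, continuous, and Lipschitz in $\omega$. The function $V^\pm$ is the unique viscosity solution of (2) with $F=F^\pm$ that has polynomial growth. In particular, the game has a value if $F^+=F^-$.*

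Optimal control is the case where $\mathsf C$ is a single point.

## 3. The Lyapunov–Krasovskii functional

Define linear maps $\ell_i$ from paths to $\mathbb R^n$ as follows. At level $0$ there is one map, $P_0$. At level $j\ge1$ there are the differences

$$\ell_{(j,k)}\omega=(P_j\omega)_{k+1}-(P_j\omega)_k,\qquad 1\le k<2^j.$$

Write $|i|$ for the level of $i$. Level $j$ has at most $2^j$ indices. Put $\Delta_j(\omega)=\max_{|i|=j}|\ell_i\omega|$. For $|i|\le N$ the map $\ell_i$ factors through $P_N$, so it also acts on $Z_N$.

**Lemma 1.** *Let $0<\gamma<1$. The constants below depend only on $\gamma$.*

*(a) For $\omega\in\Omega$,*
$$\sup_j2^{j\gamma}\Delta_j(\omega)\le\|\omega\|_\gamma\le C\sup_j2^{j\gamma}\Delta_j(\omega).$$

*(b) For $N\ge1$ there is a linear map $Q_N$ from $Z_N$ to Lipschitz paths with $P_NQ_N=\mathrm{Id}$ and*
$$\|Q_Nz\|_\gamma\le C\max_{j\le N}2^{j\gamma}\Delta_j(z).$$
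*The map $J_N=Q_NP_N$ satisfies*
$$\|J_N\omega\|\le2\|\omega\|,\qquad \|J_N\omega\|_\gamma\le C\|\omega\|_\gamma,\qquad \|J_N\omega-\omega\|\le2^{1-N\gamma}\|\omega\|_\gamma.$$

*Proof.* (a) The first inequality is immediate. Let $\bar\omega_j$ be the step function with values $P_j\omega$. Then $\|\bar\omega_0\|=\Delta_0$ and $\|\bar\omega_j-\bar\omega_{j-1}\|\le\Delta_j/2$. Hence $\|\omega-\bar\omega_j\|\le\sum_{l>j}\Delta_l$.

If $2^{-j-1}<|s-s'|\le2^{-j}$, then $s$ and $s'$ lie in equal or adjacent cells of level $j$. Therefore $|\omega(s)-\omega(s')|\le\Delta_j+2\sum_{l>j}\Delta_l$. Summing geometric series gives (a).

(b) Put $y_0=z_1$, $y_{2^N}=z_{2^N}$, and $y_k=(z_k+z_{k+1})/2$ otherwise. Let $Q_Nz$ be piecewise linear, with value $y_k$ at $k2^{-N}$ and value $2z_k-(y_{k-1}+y_k)/2$ at the midpoint of the $k$-th cell.

On that cell, $Q_Nz$ has mean $z_k$ and differs from $z_k$ by at most $\Delta_N(z)/2$. This gives $P_NQ_N=\mathrm{Id}$ and both estimates in the supremum norm. The slope of $Q_Nz$ is at most $2^{N+1}\Delta_N(z)$, so $\Delta_j(Q_Nz)\le2^{N+1-j}\Delta_N(z)$ for $j>N$. The Hölder estimates now follow from (a). ∎

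The same proof works for paths with values in a Banach space.

For $|i|=j$, put $k_{m,i}(t)=\ell_iK_m(\cdot,t)$. This is continuous in $t$. By (K1), (K2), Minkowski's inequality and $K_m(0,\cdot)=0$,

$$\sup_t|k_{m,i}(t)|\le C2^j,\qquad \|k_{m,i}\|_{L^m}\le C2^{-jH}. \tag{5}$$

Define the *tempering rate* $\nu_i=2^{jH}|k_{1,i}|+2^{2jH}|k_{2,i}|^2$. By (5),

$$\sup_t\nu_i(t)\le C2^{4j},\qquad \int_0^1\nu_i\,dt\le C. \tag{6}$$

Thus the rates may be large, but their integrals are bounded uniformly in $i$.

Let $0<\gamma<H$, and let $p$ be an even integer with $p(H-\gamma)\ge6$. Define

$$w_i(t)=\exp\Big(p^2\int_t^1\nu_i\,dr\Big),\qquad \psi_i(t,\omega)=2^{|i|\gamma p}\,w_i(t)\,|\ell_i\omega|^p,\qquad \Psi=\sum_i\psi_i\in[0,\infty].$$

Let $\Psi_{\le N}$ and $\Psi_{>N}$ be the sums over $|i|\le N$ and $|i|>N$. The first is cylindrical. All these sums are lower semicontinuous on $[0,1]\times\Omega$.

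For $\rho\ge0$ put

$$\mathcal M_\rho\varphi=\partial_t\varphi+\rho|\nabla\varphi|+\rho^2|\nabla^2\varphi|.$$

This operator is subadditive in $\varphi$. Finally, for a constant $\mu$ chosen below, let

$$G=e^{\mu(1-t)}(1+\Psi),\qquad G_N=e^{\mu(1-t)}(1+\Psi_{\le N}).$$

**Lemma 2.** *There are $c_0,\theta,\mu>0$, independent of $N$ and $\rho$, with the following properties.*

*(a) We have $\Psi(t,\omega)\ge c_0\|\omega\|_\gamma^p$ and $\Psi_{\le N}(t,z)\ge c_0\|Q_Nz\|_\gamma^p$. Moreover,*
$$S_N(t,\omega,\omega'):=\Psi_{\le N}(t,\omega-\omega')+\Psi_{>N}(t,\omega)+\Psi_{>N}(t,\omega')\ge c_0\|\omega-\omega'\|^p.$$

*(b) We have $\mathcal M_\rho\Psi_{\le N}\le\theta\rho^p$. For $\rho=L_{Q_Nz}$, we have $\mathcal M_\rho G_N(t,z)\le-1$.*

*(c) If $p(\beta-\gamma)\ge6$, then $\Psi_{>N}$ and $G$ belong to $\mathcal C$. On $[0,1)\times\Omega^\beta$ they satisfy*
$$\mathcal M_\rho\Psi_{>N}\le\theta2^{-N}\rho^p,\qquad \mathcal M_{L_\omega}G(t,\omega)\le-1.$$

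*Proof.* By (6), $1\le w_i\le C$. Part (a) follows from Lemma 1 and the inequality $|x-x'|^p\le2^{p-1}(|x|^p+|x'|^p)$.

Fix $i$ of level $j$, and put $x=|\ell_i\omega|$ and $y=2^{-jH}\rho$. Both $x^{p-1}y$ and $x^{p-2}y^2$ are at most $x^p+y^p$. Hence

$$\begin{aligned}\rho|\nabla\psi_i|+\rho^2|\nabla^2\psi_i|&\le p^2\,2^{j\gamma p}w_i\big(2^{jH}|k_{1,i}|\,x^{p-1}y+2^{2jH}|k_{2,i}|^2x^{p-2}y^2\big)\\&\le p^2\,2^{j\gamma p}w_i\nu_i\,(x^p+y^p).\end{aligned}$$

The tempering gives $\partial_t\psi_i=-p^22^{j\gamma p}w_i\nu_ix^p$, which cancels the term in $x^p$. By (6),

$$\mathcal M_\rho\psi_i\le C\,2^{4j-jp(H-\gamma)}\rho^p\le C\,2^{-2j}\rho^p. \tag{7}$$

Summing (7) over $|i|\le N$ gives the first bound in (b).

Suppose that $p(\beta-\gamma)\ge6$. On $\Omega_R^\beta$ we have $x\le R2^{-j\beta}$. By (5) and (6), $\psi_i$ and its three derivatives are then bounded by $C_R2^{4j-jp(\beta-\gamma)}\le C_R2^{-2j}$. So the series converge uniformly on $[0,1]\times\Omega^\beta_R$, and $\Psi,\Psi_{>N},G\in\mathcal C$. Summing (7) gives $\mathcal M_\rho\Psi\le\theta\rho^p$ and the stated bound for $\Psi_{>N}$.

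By (a), we can choose $\mu$ so that
$$\theta L_\omega^p\le(\mu-1)(1+\Psi(t,\omega)),\qquad \theta L_{Q_Nz}^p\le(\mu-1)(1+\Psi_{\le N}(t,z)).$$
The bounds for $G$ and $G_N$ follow. ∎

## 4. Proof of Theorem A

In this section take $\gamma=\beta/2$ and an even $p>n_0$ with $p\beta\ge12$. Then all of Lemma 2 applies. We write $\mathcal P^{2,\pm}$ and $\bar{\mathcal P}^{2,\pm}$ for the finite-dimensional parabolic semijets and their closures [5, Section 8].

### Reduction to finite dimensions

Given $\kappa,A,\lambda>0$ and $N\ge1$, put

$$A_t=Ae^{\lambda(1-t)},\qquad \chi=\kappa G+A_t\Psi_{>N}.$$

The functions $u-\kappa G$ and $u-\chi$ are upper semicontinuous on $[0,1]\times\Omega$. They are at most $C(1+\|\omega\|^{n_0})-\kappa c_0\|\omega\|^p_\gamma$. Hence they are bounded above and have compact superlevel sets.

Let $\hat u$ be the upper semicontinuous envelope, on $[0,1]\times Z_N$, of

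$$(t,z)\mapsto\sup\{(u-\chi)(t,\omega):\ \omega\in\Omega^\beta,\ P_N\omega=z\}.$$

It is finite, because $\omega=Q_Nz$ is admissible.

**Lemma 3.** *(a) For each $(t,z)$ there is $\omega\in\Omega$ with $P_N\omega=z$ and $(u-\chi)(t,\omega)\ge\hat u(t,z)$. In particular, $\hat u$ has compact superlevel sets.*

*(b) If $0<t<1$ and $(\tau,\xi,Y)\in\bar{\mathcal P}^{2,+}\hat u(t,z)$, then this $\omega$ can be chosen so that also*

$$\tau+F\big(t,\omega,\hat u(t,z),(K_1^N)^*\xi,(K_2^N)^*YK_2^N\big)\ge\kappa+A_t\big(\lambda\Psi_{>N}(t,\omega)-\theta2^{-N}L_\omega^p\big). \tag{8}$$

*Proof.* (a) Choose $(t_k,\omega_k)$ with $(t_k,P_N\omega_k)\to(t,z)$ and $(u-\chi)(t_k,\omega_k)\to\hat u(t,z)$. By compactness, a subsequence of $\omega_k$ converges. By upper semicontinuity, its limit has the required properties.

(b) First let the jet belong to $\mathcal P^{2,+}\hat u(t,z)$. Since $\hat u$ is bounded above, there is $\phi\in C^{1,2}([0,1]\times Z_N)$ with value $\hat u(t,z)$ and derivatives $(\tau,\xi,Y)$ at $(t,z)$, such that

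$$(\hat u-\phi)(s,y)\le-|s-t|^2-|y-z|^4\quad\text{for all }(s,y). \tag{9}$$

Then $\varphi=\phi+\chi$ belongs to $\mathcal C$, and $\sup(u-\varphi)=\sup(\hat u-\phi)=0$.

Take the sequence $(t_k,\omega_k)$ given by the Definition. By (9), $(t_k,P_N\omega_k)\to(t,z)$. Consequently $r_k:=(u-\chi)(t_k,\omega_k)\to\hat u(t,z)$, and (3) holds because $0<t<1$. Along a subsequence, $\omega_k$ converges to a path $\omega$ as in (a).

Since $u(t_k,\omega_k)\ge r_k$, conditions (F1) and (F2) bound the bracket in (3) above by

$$\partial_t\phi+F(t_k,\omega_k,r_k,\nabla\phi,\nabla^2\phi)+\mathcal M_{L_{\omega_k}}\chi(t_k,\omega_k).$$

By Lemma 2(c), the last term is at most

$$-\kappa-A_{t_k}\big(\lambda\Psi_{>N}(t_k,\omega_k)-\theta2^{-N}L_{\omega_k}^p\big).$$

Continuity of $F$ and lower semicontinuity of $\Psi_{>N}$ now give (8).

For a jet in $\bar{\mathcal P}^{2,+}$, apply this to the approximating jets. The values of $\hat u$ converge along them, so the resulting paths lie in a compact set. Passing to the limit in the same way gives (8). ∎

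We apply the same construction to $-v$ and $\tilde F$, and call the resulting function $-\hat v$.

### Choice of parameters

Suppose that $u>v$ at some $(t_0,\omega_0)\in(0,1)\times\Omega^\beta$. We choose the parameters in the following order.

1. Choose $\kappa>0$ so that $2\delta:=(u-v-2\kappa G)(t_0,\omega_0)-\kappa/t_0>0$.

2. Let $C_0>0$ bound both $u-\kappa G$ and $-v-\kappa G$ from above. Let $\mathcal K\subset\Omega$ be the compact set of paths at which one of these two functions is at least $-C_0$ for some $t$. Choose $R\ge C_0$ with $\|\omega\|\le R$ on $\mathcal K$.

3. Take $\Lambda$ from (F3) for this $R$ and $\eta=\kappa$. Put $\lambda=(\theta\Lambda^p+1)/c_0$.

4. Choose $A$ so large that
$$\Lambda d-Ad^p\le\kappa/4\quad\text{for all }d\ge0, \tag{10}$$
$$u(1,\omega)-v(1,\omega')-Ac_0\|\omega-\omega'\|^p<\delta\quad\text{for all }\omega,\omega'\in\mathcal K. \tag{11}$$
If (11) failed for all $A$, compactness and semicontinuity would give a path with $(u-v)(1,\omega)\ge\delta$, contrary to the hypothesis.

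5. Choose $N$ so large that
$$2Ae^\lambda\theta2^{-N}L^p(1+R)^p\le\kappa/4,\qquad 2Ae^\lambda\Psi_{>N}(t_0,\omega_0)\le\delta. \tag{12}$$

### Doubling of variables

Put $\psi=A_t\Psi_{\le N}$ and

$$\Phi(t,z,z')=\hat u(t,z)-\hat v(t,z')-\psi(t,z-z')-\kappa/t.$$

By (12), $\Phi(t_0,P_N\omega_0,P_N\omega_0)\ge\delta$. By Lemma 3(a), $\Phi$ attains its maximum at some $(t,z,z')$ with $t>0$. At that point,

$$-C_0\le\hat v(t,z')<\hat u(t,z)\le C_0.$$

Hence any paths $\omega,\omega'$ that Lemma 3 supplies at $(t,z)$ and $(t,z')$ belong to $\mathcal K$.

If $t=1$, then $\delta\le u(1,\omega)-v(1,\omega')-AS_N(1,\omega,\omega')$. This contradicts (11) and Lemma 2(a). So $0<t<1$.

We now apply the parabolic theorem of sums [5, Theorem 8.3] to $\hat u$ and $-\hat v$, with time reversed. Its hypothesis is that the time components of nearby superjets are bounded below whenever the function values and the other components are bounded. This follows from (8), because the arguments of $F$ then range over a compact set.

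Write $\xi=D\psi(t,z-z')$ and $B=D^2\psi(t,z-z')$. For each $\varepsilon>0$, the theorem gives

$$(\tau,\xi,Y)\in\bar{\mathcal P}^{2,+}\hat u(t,z),\qquad (\tau',\xi,Y')\in\bar{\mathcal P}^{2,-}\hat v(t,z'),\qquad \tau-\tau'=\partial_t\psi-\kappa/t^2,$$

such that

$$\langle Yy,y\rangle-\langle Y'y',y'\rangle\le\langle(B+2\varepsilon B^2)(y-y'),y-y'\rangle\quad\text{for all }y,y'\in Z_N.$$

Put $\Gamma=(K_2^N)^*YK_2^N$ and $\Gamma'=(K_2^N)^*Y'K_2^N$. Take $y=K_2^Ne$ and $y'=K_2^Ne'$ above. For small $\varepsilon$, the pair $\Gamma,\Gamma'$ then satisfies the hypothesis of (F3) with

$$\zeta=|\nabla^2\psi|+\frac{\kappa}{16\Lambda R^2}.$$

Let $\omega,\omega'\in\mathcal K$ be given by Lemma 3(b) for these jets. Put $d=\|\omega-\omega'\|\le2R$ and

$$I=\tau-\tau'+F(t,\omega,\hat u(t,z),\nabla\psi,\Gamma)-F(t,\omega',\hat v(t,z'),\nabla\psi,\Gamma').$$

Adding the two instances of (8) and using (12) gives

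$$I\ge\tfrac74\kappa+A_t\lambda\big(\Psi_{>N}(t,\omega)+\Psi_{>N}(t,\omega')\big).$$

On the other hand, (F1), (F3), $\Lambda\ge1$ and Lemma 2(b) give

$$\begin{aligned}I&\le\tfrac54\kappa+\Lambda d+\mathcal M_{\Lambda d}\psi(t,z-z')\\&\le\tfrac54\kappa+\Lambda d+A_t\big(\theta\Lambda^pd^p-\lambda\Psi_{\le N}(t,\omega-\omega')\big).\end{aligned}$$

Combine the two bounds, and use Lemma 2(a), the choice of $\lambda$, and (10):

$$\frac\kappa2\le\Lambda d+A_t\big(\theta\Lambda^pd^p-\lambda S_N(t,\omega,\omega')\big)\le\Lambda d-Ad^p\le\frac\kappa4.$$

This contradiction proves $u\le v$ on $(0,1]\times\Omega^\beta$. The statement for continuous $u,v$ follows by density. ∎

## 5. Limits of finite-dimensional solutions

**Lemma 4.** *Assume (F1) and (F2), and let $u$ be continuous on $[0,1]\times\Omega$. Let $u_N\in C([0,1]\times Z_N)$ be viscosity solutions, in the usual sense on $(0,1)\times Z_N$, of*

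$$\partial_tu_N+F\big(t,Q_Nz,u_N,(K_1^N)^*Du_N,(K_2^N)^*D^2u_N\,K_2^N\big)=\epsilon_N(t,z). \tag{13}$$

*Suppose that, for all $R$ and all $T'<1$, the following limits hold uniformly over $z$ with $Q_Nz\in\Omega_R^\beta$:*

* *$u_N(t,z)-u(t,Q_Nz)\to0$, uniformly in $t\in[0,1]$;*
* *$\epsilon_N(t,z)\to0$, uniformly in $t\in(0,T']$.*

*Then $u$ is a viscosity solution.*

*Proof.* By symmetry it suffices to prove the subsolution property. This time use Lemma 2(a,b) with $\gamma=\beta$ and $p(H-\beta)\ge6$. The corresponding $G$ is finite on Lipschitz paths.

Let $\varphi\in\mathcal C$ with $M=\sup(u-\varphi)<\infty$. By repeating terms, index its cylindrical approximations so that, for large $N$, $\varphi_N$ depends only on $(t,P_N\omega)$.

Fix $\varepsilon>0$. For $\omega\in\Omega^\beta$, the paths $J_N\omega$ converge to $\omega$ within a ball of $\Omega^\beta$. So there is $(t_0,\omega_0)$, with $\omega_0$ Lipschitz, such that $(u-\varphi)(t_0,\omega_0)>M-\varepsilon$. Choose $\kappa>0$ with $\kappa G(t_0,\omega_0)\le\varepsilon$.

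The set $D_N=\{(t,z):\kappa G_N(t,z)\le5\varepsilon\}$ is compact and contains $(t_0,P_N\omega_0)$. By Lemma 2(a), all paths $Q_Nz$ with $(t,z)\in D_N$ lie in one ball $\Omega_R^\beta$ that does not depend on $N$. Thus, for large $N$,

$$|(u_N-\varphi_N)(t,z)-(u-\varphi)(t,Q_Nz)|\le\varepsilon\ \text{ on }D_N,\qquad (u-\varphi)(t_0,J_N\omega_0)>M-\varepsilon.$$

Let $(t_N,z_N)$ maximize $u_N-\varphi_N-\kappa G_N$ on $D_N$. The maximum exceeds $M-3\varepsilon$. Therefore

$$\kappa G_N(t_N,z_N)<4\varepsilon,\qquad (u-\varphi)(t_N,Q_Nz_N)>M-4\varepsilon.$$

The first inequality shows that $(t_N,z_N)$ is a local maximum in $[0,1]\times Z_N$. Along a subsequence, $(t_N,Q_Nz_N)$ converges to some $(t_\varepsilon,\omega_\varepsilon)\in[0,1]\times\Omega_R^\beta$, at which $u-\varphi\ge M-4\varepsilon$.

Suppose that $0<t_\varepsilon<1$. For large $N$ in the subsequence, (13), (F2) and Lemma 2(b) give, at $(t_N,z_N)$,

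$$\epsilon_N\le\partial_t\varphi_N+F(t_N,Q_Nz_N,u_N,\nabla\varphi_N,\nabla^2\varphi_N)-\kappa.$$

In the limit, the bracket in (3) is nonnegative at $(t_\varepsilon,\omega_\varepsilon)$. Now let $\varepsilon\to0$ along a sequence for which $t_\varepsilon$ converges. This gives the sequence required by the Definition. ∎

**Consistency.** Let $u$ be continuous. Suppose that its restriction belongs to $\mathcal C$ and solves the equation pointwise on $(0,1)\times\Omega^\beta$. Its cylindrical approximations satisfy (13) classically, with $\epsilon_N$ defined as the residual. By (F1), they also satisfy it in the viscosity sense. The residuals tend to zero as required, by continuity of $F$ and compactness of $[0,T']\times\Omega_R^\beta$. So $u$ is a viscosity solution.

## 6. Proof of Theorem B

Fix $p$ with $p(H-\beta)\ge6$.

**Lemma 5.** *Let $b_l,\sigma_l$ be progressively measurable processes, bounded by a random variable in $L^p$. Then*

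$$I_r(s)=\int_t^rK_1(s,l)b_l\,dl+\int_t^rK_2(s,l)\sigma_l\,dW_l$$

*has a continuous adapted $\Omega$-valued version. This version satisfies*

$$P_NI_r=\int_t^rK_1^Nb\,dl+\int_t^rK_2^N\sigma\,dW, \tag{14}$$

$$\mathbb E_t\sup_{t\le r\le t'}\|I_r\|_\beta^p\le C\int_t^{t'}\mathbb E_t\big(|b_l|^p+|\sigma_l|^p\big)\,dl. \tag{15}$$

*Proof.* Let $z^N_r$ be the right side of (14). For $|i|=j\le N$, the process

$$y_i(r):=\ell_iz_r^N=\int_t^rk_{1,i}b\,dl+\int_t^rk_{2,i}\sigma\,dW$$

does not depend on $N$. By Hölder's inequality and (5), for $m=1,2$ and any function $x\ge0$,

$$\Big(\int|k_{m,i}|^mx^m\Big)^{p/m}\le\|k_{m,i}\|_{L^m}^{p-m}\,\|k_{m,i}\|_\infty^m\int x^p\le C2^{4j-jHp}\int x^p.$$

By the Burkholder–Davis–Gundy inequality, the sum $\sum_i2^{|i|\beta p}\,\mathbb E_t\sup_{r\le t'}|y_i(r)|^p$ is therefore bounded by the right side of (15).

The construction of $Q_N$ gives
$$\|Q_{N+1}z^{N+1}_r-Q_Nz^N_r\|\le\Delta_N(z^N_r)+\Delta_{N+1}(z^{N+1}_r).$$
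So, almost surely, $Q_Nz^N_r$ converges in $\Omega$ uniformly in $r$. The limit satisfies (14), and it satisfies (15) by Lemma 1(b).

It remains to identify the limit. For fixed $s$, $(Q_Nz_r^N)(s)$ is the integral that defines $I_r(s)$, with $K_m(s,l)$ replaced by $(J_NK_m(\cdot,l))(s)$. Apply Lemma 1(b) to the $L^m$-valued path $s\mapsto K_m(s,\cdot)$, which is Hölder by (K2). It shows that these kernels converge to $K_m(s,\cdot)$ in $L^m$. Hence the limit is a version of $I$. ∎

By (15), Picard iteration gives a unique continuous adapted solution of (4) with $\mathbb E\sup_r\|\mathbf X_r\|^p<\infty$. Gronwall's lemma gives, uniformly in $t$ and the controls,

$$\mathbb E_t\sup_r\|\mathbf X_r-\omega\|_\beta^p\le C(1+\|\omega\|)^p,\qquad \mathbb E_t\sup_r\|\mathbf X_r^\omega-\mathbf X_r^{\omega'}\|^p\le C\|\omega-\omega'\|^p. \tag{16}$$

Hence $\mathcal J$ and $V^\pm$ have linear growth and are Lipschitz in $\omega$, almost surely and with deterministic constants.

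Let $\mathbf X^N$ solve (4) with the coefficients evaluated at $J_N\mathbf X^N_l$. By Lemma 1(b),

$$\|J_N\mathbf X_l^N-\mathbf X_l\|\le2\|\mathbf X_l^N-\mathbf X_l\|+2^{1-N\beta}\|\mathbf X_l\|_\beta.$$

So (15), (16) and Gronwall's lemma give, for $\omega\in\Omega^\beta$,

$$\mathbb E_t\sup_r\|J_N\mathbf X_r^N-\mathbf X_r\|^p\le C2^{-N\beta p}(1+\|\omega\|_\beta)^p. \tag{17}$$

By (14), the process $Z=P_N\mathbf X^N$ solves the finite-dimensional SDE

$$dZ_r=K_1^N(r)\,b(r,Q_NZ_r,a_r,c_r)\,dr+K_2^N(r)\,\sigma(r,Q_NZ_r,a_r,c_r)\,dW_r,\qquad Z_t=P_N\omega.$$

Let $V_N^\pm$ be the values of the game for $Z$ with running payoff $f(r,Q_Nz,a,c)$ and terminal payoff $g(Q_Nz)$. The controls and strategies are the same as before.

We use the following result of Buckdahn and Li [4, Proposition 4.1 and Theorem 5.1, arXiv numbering]. Consider a finite-dimensional game with compact control sets, whose data are continuous in time and controls and uniformly Lipschitz in the state. Then its lower and upper values are deterministic and continuous, and are viscosity solutions of the lower and upper Isaacs equations.

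The game for $Z$ satisfies these hypotheses. Its Isaacs equations are (13) with $F=F^\pm$ and $\epsilon_N=0$.

Estimate (17) is uniform in the controls. Therefore, almost surely,

$$|V^\pm(t,\omega)-V_N^\pm(t,P_N\omega)|\le C2^{-N\beta}(1+\|\omega\|_\beta). \tag{18}$$

It follows that, for $\omega\in\Omega^\beta$, the function $V^\pm(\cdot,\omega)$ is deterministic and continuous. The Lipschitz bound extends this to all $\omega\in\Omega$ and gives joint continuity. Clearly $V^\pm(1,\cdot)=g$. By (18) with $\omega=Q_Nz$, Lemma 4 applies, so $V^\pm$ is a viscosity solution.

Finally, $F^\pm$ is continuous and satisfies (F1). It satisfies (F2) because $b$ and $\sigma$ have linear growth. Under the hypothesis of (F3), for fixed $(t,a,c)$,

$$\sum_k\big(\langle\Gamma\sigma_k(\omega),\sigma_k(\omega)\rangle-\langle\Gamma'\sigma_k(\omega'),\sigma_k(\omega')\rangle\big)\le\zeta\sum_k|\sigma_k(\omega)-\sigma_k(\omega')|^2\le C\zeta d^2.$$

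The terms in $b$ and $f$ contribute at most $C(1+|q|)d$, so (F3) holds. Theorem A now gives uniqueness, and it gives $V^+=V^-$ when $F^+=F^-$. ∎

## 7. The verbatim definition does not give uniqueness

Take $n=1$, $\mathcal E=\mathbb R$ and $K_1(s,t)=\alpha(s-t)^{\alpha-1}$ for $s>t$, with $0<\alpha<1$.

Call a functional $\varphi$ on $[0,1)\times\Omega$ *locally smooth* if it has derivatives $\partial_t\varphi,\nabla\varphi$ that are locally bounded for the supremum norm, and if it obeys the chain rule along the curves $r\mapsto\big(r,\omega+x\int_t^rK_1(\cdot,l)\,dl\big)$, $x\in\mathbb R$. The verbatim Crandall–Lions definition would test with such functionals at attained local extrema.

**Proposition C.** *There is a bounded Lipschitz function $u$, with $u(1,\cdot)=0$ and $u>0$ for $t<1$, such that $u-\varphi$ has no local extremum in $[0,1)\times\Omega$ for any locally smooth $\varphi$.*

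Under the verbatim definition, every positive multiple of $u$ would thus solve every equation (2) with $g=0$.

*Proof.* Let $(I_k)_{k\ge1}$ enumerate the closed subintervals of $[0,1]$ with rational endpoints. Put

$$u(t,\omega)=(1-t)\Big(4+\sum_k2^{-k}\big(\arctan\max_{I_k}\omega+\arctan\min_{I_k}\omega\big)\Big).$$

Fix $(t,\omega)$ with $t<1$, and fix a small $\varepsilon>0$. Follow the curve above with $x=\varepsilon\delta^{-\alpha}$ for a time $\delta$. This adds to $\omega$ the path

$$e_\delta(s)=\varepsilon\delta^{-\alpha}\big((s-t)_+^\alpha-(s-t-\delta)_+^\alpha\big).$$

We have $0\le e_\delta\le\varepsilon$ and $e_\delta(t+\delta)=\varepsilon$. The intermediate paths also stay within $\varepsilon$ of $\omega$. By the chain rule,

$$\varphi(t+\delta,\omega+e_\delta)-\varphi(t,\omega)=O(\delta+\varepsilon\delta^{1-\alpha})\to0\quad\text{as }\delta\to0.$$

Choose $I_k$ containing some interval $[t,t+\delta_0]$, such that $\omega$ oscillates by at most $\varepsilon/2$ on $I_k$. For $\delta\le\delta_0$, adding $e_\delta$ raises $\max_{I_k}\omega$ by at least $\varepsilon/2$, and it lowers no term of the sum. Hence

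$$\liminf_{\delta\to0}u(t+\delta,\omega+e_\delta)>u(t,\omega).$$

Since $\varepsilon$ is arbitrarily small, $(t,\omega)$ is not a local maximum of $u-\varphi$. The same argument with $-e_\delta$ excludes a local minimum. ∎

**Scope.** Comparison holds for every $F$ satisfying (F1)–(F3). Existence is proved for Bellman and Isaacs equations with Lipschitz data, so square-root coefficients are not covered. We make no claim about optimal feedback controls.

## References

1. E. Abi Jaber, E. Miller, H. Pham, *Linear–quadratic control for a class of stochastic Volterra equations: solvability and approximation*, Ann. Appl. Probab. 31 (2021).
2. G. Bolli, F. de Feo, *Optimal control of stochastic Volterra integral equations with completely monotone kernels and stochastic differential equations on Hilbert spaces with unbounded control and diffusion operators*, arXiv:2602.17578.
3. O. Bonesini, A. Jacquier, A. Pannier, *Rough volatility, path-dependent PDEs and weak rates of convergence*, preprint (2023).
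4. R. Buckdahn, J. Li, *Stochastic differential games and viscosity solutions of Hamilton–Jacobi–Bellman–Isaacs equations*, SIAM J. Control Optim. 47 (2008); arXiv:math/0702131.
5. M. G. Crandall, H. Ishii, P.-L. Lions, *User's guide to viscosity solutions of second order partial differential equations*, Bull. Amer. Math. Soc. 27 (1992).
6. I. Ekren, N. Touzi, J. Zhang, *Viscosity solutions of fully nonlinear parabolic path dependent PDEs: Part II*, arXiv:1210.0007.
7. J. Feng, T. G. Kurtz, *Large Deviations for Stochastic Processes*, Amer. Math. Soc., 2006.
8. I. Gasteratos, A. Pannier, *Kolmogorov equations for stochastic Volterra processes with singular kernels*, preprint (2025).
9. M. I. Gomoyunov, *Minimax solutions of Hamilton–Jacobi equations with fractional coinvariant derivatives*, arXiv:2011.11306.
10. M. I. Gomoyunov, *On viscosity solutions of path-dependent Hamilton–Jacobi–Bellman–Isaacs equations for fractional-order systems*, arXiv:2109.02451.
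11. M. I. Gomoyunov, *Zero-sum games for Volterra integral equations and viscosity solutions of path-dependent Hamilton–Jacobi equations*, arXiv:2404.10428.
12. Z. Ciesielski, *On the isomorphisms of the spaces $H_\alpha$ and $m$*, Bull. Acad. Polon. Sci. 8 (1960).
13. P.-L. Lions, *Viscosity solutions of fully nonlinear second-order equations and optimal stochastic control in infinite dimensions. III*, J. Funct. Anal. 86 (1989).
14. D. Possamaï, M. Talbi, *Optimal control of Volterra integral diffusions and application to contract theory*, arXiv:2511.09701.
15. Z. Ren, N. Touzi, J. Zhang, *Comparison of viscosity solutions of fully nonlinear degenerate parabolic path-dependent PDEs*, arXiv:1511.05910.
16. S. Tang, J. Zhou, *Viscosity solutions of second order path-dependent partial differential equations and applications*, arXiv:2405.06309.
17. F. Viens, J. Zhang, *A martingale approach for fractional Brownian motions and related path dependent PDEs*, Ann. Appl. Probab. 29 (2019); arXiv:1712.03637.
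18. J. Zhou, *Viscosity solutions to second order path-dependent Hamilton–Jacobi–Bellman equations and applications*, arXiv:2005.05309.
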